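\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,tikz}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\st}{\ : \ }
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\MIN}{\mathrm{MIN}}
\newcommand{\MAX}{\mathrm{MAX}}
\newcommand{\PSD}{\mathrm{PSD}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{Normed spaces with a unique operator space structure}
\author{Claude}
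\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle a problem going back to Paulsen (1992), by determining the complex normed spaces whose minimal and maximal operator space structures coincide. Beyond dimension one, the known examples were $\ell_1^2$ and $\ell_\infty^2$. We show that they are the endpoints of a one-parameter family of examples, namely the spaces of functions $\lambda \mapsto \alpha+\beta\lambda$ on an arc of the unit circle, with the supremum norm, and that this family is the complete list. The new examples come from a factorisation identity of CHSH type. To exclude all other spaces we apply a theorem of Aubrun, Lami, Palazuelos and Pl\'avala to the faces of the unit ball, together with a perturbation argument in a disc. As an application, the analogue of Ando's dilation theorem fails, already for $4\times 4$ matrices, on every unit ball of $\C^2$ outside this family.
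\end{abstract}

\maketitle

\section{Introduction}

Operator spaces are a basic tool in dilation theory, in the study of $C^*$-algebras and in quantum information. Any complex normed space $X$ can be realised isometrically as a space of operators on a Hilbert space, and each realisation induces norms on the spaces of matrices with entries in $X$. Among these families of norms there is a smallest one, $\MIN(X)$, and a largest one, $\MAX(X)$~\cite{BP91}. For an $m \times m$ matrix $z$ with entries in $X$, they are given by
\[ \|z\|_{\MIN} = \sup_{\varphi} \|(\varphi(z_{kl}))_{k,l}\| \quad \textnormal{and} \quad \|z\|_{\MAX} = \sup_{A} \|(A(z_{kl}))_{k,l}\| , \]
where $\varphi$ ranges over the contractive linear functionals on $X$, and $A$ over the contractive linear maps from $X$ to matrix algebras.

This paper is about the following question: for which $X$ do we have $\MIN(X)=\MAX(X)$? We call such spaces \emph{rigid}. They are the spaces whose norm determines the operator space structure. The question originates in work of Paulsen~\cite{Paulsen92}, who showed that rigidity of $X$ is necessary for an analogue of Ando's dilation theorem to hold on the unit ball of $X$. He also proved that $\ell_1^2$ and $\ell_\infty^2$ are rigid, and that no space of dimension $5$ or more (finite or not) is. Dimensions $3$ and $4$ were excluded by Ricard, see~\cite[Exercise 3.7]{Pisier03}. Dimension $2$ remained open~\cite{MPV19}, and as far as we know no further example had been found.

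Our main result is a complete classification. For $0<\theta\leq\pi$, let $X_\theta$ be $\C^2$ with the norm
\[ \|(\alpha,\beta)\| = \max_{|t|\leq\theta} |\alpha+\beta e^{it}| . \]
Then $X_\pi=\ell_1^2$, and we set $X_0=\ell_\infty^2$. We prove that the rigid spaces of dimension at least $2$ are exactly the spaces $X_\theta$, for $0\leq\theta\leq\pi$. They are pairwise non-isometric, so there is a continuum of new examples. The family is stable under duality, and $X_{\pi/2}$ is isometric to its own dual.

Earlier work in dimension $2$ proceeded by ruling out classes of spaces. Testing rigidity on rows and columns gives a necessary condition, studied by Bagchi and Misra~\cite{BM95} and, under the name of $2$-summing property, by Arias, Figiel, Johnson and Schechtman~\cite{AFJS95}. This condition is not sufficient. Misra, Pal and Varughese~\cite{MPV19} treated the two-dimensional subspaces of $M_2$ and their duals, and Ray~\cite{Ray20} excluded further families. We refer to~\cite{GMMR26} for recent work on related tensor norm constants.

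The question has a counterpart for ordered vector spaces, which was solved by Aubrun, Lami, Palazuelos and Pl\'avala~\cite{ALPP21} as part of their proof of Barker's conjecture: the minimal and maximal operator systems over a cone agree only when the cone is simplicial. Their key idea is that every non-simplicial cone can be sandwiched between a kite and a square without its corners, and that the four vertices of the kite produce an explicit tensor separating the minimal from the maximal tensor product.

We apply their theorem to the faces of the dual unit ball of $X$, which are planar convex sets. There is one essential difference. Positivity confines a face by half-planes, whereas contractivity confines it by discs, and a constraint coming from a disc can rule out the tensor given by that theorem. We show that this can only happen if the face has three points on a circumscribed circle. A sandwiching between a kite and the corresponding disc then forces all the extreme points of the face onto that circle. This is how arcs arise.

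As a byproduct, we obtain an extension to pairs of matrices of the constrained dilation theorem of Choi and Li~\cite{ChoiLi01} (see Corollary~\ref{cor:dilation}).

\section{Notation and statement of the main results}

\subsection{Unit balls and their faces} \label{sec:faces}

From now on, normed spaces are complex and finite-dimensional. We write $B_X$ for the closed unit ball of $X$, $X^*$ for the dual space, $\T$ for the unit circle and $\D$ for the \emph{closed} unit disc. The space $M_n$ of $n\times n$ matrices carries the operator norm. For $T\in M_n$ we set $\re T=(T+T^*)/2$, and we denote by $W(T)=\{\xi^*T\xi \st |\xi|=1\}$ the numerical range. If $\ell(\lambda)=c+\re(d\lambda)$ is a real affine function on $\C$, we set $\ell(T)=cI+\re(dT)$.

We say that $x\in B_X$ and $\varphi\in B_{X^*}$ are \emph{incident} if $|\varphi(x)|=1$. An \emph{extreme line} of a unit ball is a complex line spanned by one of its extreme points. Since the points of $\T$ are extreme in $\D$, the following holds when $\dim X=2$:
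\begin{equation} \label{eq:two}
\textnormal{a functional incident with two linearly independent vectors is extreme in } B_{X^*}.
\end{equation}
The same is true with the roles of $X$ and $X^*$ exchanged.

A unit vector $x$ defines the \emph{face} $F(x)=\{\varphi\in B_{X^*} \st \varphi(x)=1\}$. A point of $F(x)$ is extreme in $F(x)$ if and only if it is extreme in $B_{X^*}$. If $(x,y)$ is a basis of $X$, then $\varphi\mapsto\varphi(y)$ is an affine bijection from $F(x)$ onto a compact convex subset of $\C$, which we denote by $G(x,y)$. Clearly
\begin{equation} \label{eq:lower}
|\alpha+\beta\lambda|\leq\|\alpha x+\beta y\| \qquad \textnormal{for } \lambda\in G(x,y) \textnormal{ and } \alpha,\beta\in\C .
\end{equation}

Let $S\subset\T$ be a closed set with at least three points. A \emph{gap} of $S$ is a connected component of $\T\setminus S$. For every $p\in\D\setminus\conv S$ there is a gap, with endpoints $a$ and $b$, such that the line $(ab)$ strictly separates $p$ from each point of $S\setminus\{a,b\}$. We then say that $p$ lies \emph{beyond} this gap.

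\subsection{Rigid spaces}

Let $(e_i)$ be a basis of $X$ and $(e_i^*)$ the dual basis. For linear maps $A:X\to M_n$ and $B:X^*\to M_m$, the matrix
\[ \langle A,B\rangle \coloneqq \sum_i A(e_i)\otimes B(e_i^*) \]
does not depend on the choice of the basis. An $m\times m$ matrix over $X$ is the same thing as a linear map $B:X^*\to M_m$. Its $\MIN$ norm is $\|B\|$, and its $\MAX$ norm is the supremum of $\|\langle A,B\rangle\|$ over contractions $A$. We may therefore adopt the following definition.

\begin{definition}
The space $X$ is \emph{rigid} if $\|\langle A,B\rangle\|\leq1$ for all $n,m$ and all contractions $A:X\to M_n$ and $B:X^*\to M_m$. It is \emph{$2$-rigid} if this holds for $n=m=2$.
\end{definition}

Both properties pass from $X$ to $X^*$. We use them through a standard reformulation. Call a linear map $A:X\to M_n$ \emph{separable} if it is a finite sum
\begin{equation} \label{eq:separable}
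A(x)=\sum_j \varphi_j(x)\,v_jw_j^*, \qquad \varphi_j\in B_{X^*}, \quad \sum_j v_jv_j^*\leq I, \quad \sum_j w_jw_j^*\leq I,
\end{equation}
with $v_j,w_j\in\C^n$.

\begin{lemma} \label{lem:separable}
The space $X$ is rigid if and only if every contraction $A:X\to M_n$ is separable, for every $n$. If $X$ is $2$-rigid, then every contraction $A:X\to M_2$ is separable.
\end{lemma}

\begin{proof}
If $A$ is as in~\eqref{eq:separable}, then $\langle A,B\rangle$ is obtained from $\bigoplus_j B(\varphi_j)$ by multiplying on both sides by contractions, so $\|\langle A,B\rangle\|\leq\|B\|$.

Conversely, if $X$ is rigid then every contraction $A:X\to M_n$ is completely contractive on $\MIN(X)$. The same holds for $n=2$ if $X$ is $2$-rigid, because the completely bounded norm of a map into $M_2$ is attained on $2\times2$ matrices (Smith's lemma, \cite[Proposition 8.11]{Paulsen02}). Now $\MIN(X)$ is a subspace of $C(B_{X^*})$. By the extension and factorisation theorems for completely bounded maps~\cite[Theorems 8.2 and 8.4]{Paulsen02}, we have $A(x)=V^*\pi(x)W$ for a unital $*$-representation $\pi$ of $C(B_{X^*})$ and contractions $V,W$. By the spectral theorem, the triple $(A,V^*V,W^*W)$ lies in the closure of the convex cone generated by the triples
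\[ (\varphi(\cdot)\,vw^*,\ vv^*,\ ww^*), \qquad \varphi\in B_{X^*}, \quad |v|^2+|w|^2=1 . \]
These form a compact subset of an affine hyperplane not containing $0$, so the cone is closed. This gives~\eqref{eq:separable}.
\end{proof}

For $0<\theta\leq\pi$, let $S_\theta=\{\lambda\in\T \st \re\lambda\geq\cos\theta\}$, so that the norm of $X_\theta$ is $\max_{\lambda\in S_\theta}|\alpha+\beta\lambda|$. Recall that $X_0=\ell_\infty^2$. An \emph{arc space} is a normed space isometric to $X_\theta$ for some $\theta\in[0,\pi]$.

\begin{theorem} \label{thm:main}
A normed space of dimension at least $2$ is rigid if and only if it is an arc space.
\end{theorem}

In dimension $2$ we prove more: a $2$-rigid space is already an arc space. Rigidity can thus be tested on $2\times2$ matrices.

\subsection{Consequences of Theorem~\ref{thm:main}}

\subsubsection{Constrained unitary dilations}

Choi and Li~\cite{ChoiLi01} proved that a contraction whose numerical range lies in a closed half-plane has a unitary dilation with the same property. Apart from their control on the size of the dilation, this corresponds for matrices to the case $A_0=I$ of the following statement.

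\begin{corollary} \label{cor:dilation}
Let $0<\theta<\pi$ and $A_0,A_1\in M_n$. The following are equivalent.
\begin{enumerate}
\item We have $\|\sigma A_0-\tau A_1\|\leq|\sigma-\tau e^{i\theta}|$ for all $\sigma,\tau\geq0$.
\item There are contractions $V,W$ and a unitary matrix $U$ with $\re U\geq(\cos\theta)I$, such that $A_0=V^*W$ and $A_1=V^*UW$.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication (2) $\Longrightarrow$ (1) is immediate. Under (1), the map $(\alpha,\beta)\mapsto\alpha A_0+\beta A_1$ is a contraction on $X_\theta$ by Lemma~\ref{lem:lift} below, so it has the form~\eqref{eq:separable}. Writing each $\varphi_j$ as a convex combination of extreme points and absorbing phases into $v_j$, we may assume that $\varphi_j(\alpha,\beta)=\alpha+\beta\lambda_j$ with $\lambda_j\in S_\theta$. Take $U=\diag(\lambda_j)$, and let $V$ and $W$ have rows $v_j^*$ and $w_j^*$.
\end{proof}

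\subsubsection{Classical families of norms}

The new examples lie outside the families which are usually examined.

\begin{corollary}
Let $X$ be a rigid space of dimension at least $2$.
\begin{enumerate}
\item If $X$ has a $1$-unconditional basis, then $X$ is isometric to $\ell_1^2$ or to $\ell_\infty^2$.
\item If $X$ embeds isometrically into $M_n$ for some $n$, then $X$ is isometric to $\ell_\infty^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
We will see at the end of Section~\ref{sec:arcs} that for $0<\theta<\pi$ the space $X_\theta$ has only finitely many isometries up to scalars. This gives (1). For (2), write the embedding in the form~\eqref{eq:separable}. Then $\|x\|=\max_j|\varphi_j(x)|$, so $B_{X^*}$ has finitely many extreme lines. This rules out $\theta>0$.
\end{proof}

\subsubsection{Spectral sets}

The next statement uses the construction of Parrott~\cite{Parrott70}, as in~\cite{Paulsen92}.

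\begin{corollary}
Let $X$ be $\C^2$ with a norm for which it is not an arc space. There are commuting matrices $N_1,N_2\in M_4$ such that $\|p(N_1,N_2)\|\leq\max_{B_X}|p|$ for every scalar polynomial $p$, while the same inequality fails for some linear polynomial with coefficients in $M_2$.
\end{corollary}

\begin{proof}
Since $X$ is not $2$-rigid (Theorem~\ref{thm:necessary} below), there are contractions $A:X\to M_2$ and $B:X^*\to M_2$ with $\|\langle A,B\rangle\|>1$. Put $N_i=\left(\begin{smallmatrix}0&B(e_i^*)\\0&0\end{smallmatrix}\right)$. If $|p|\leq1$ on $B_X$, the Schwarz--Pick lemma gives $\|p'(0)\|_{X^*}\leq1-|p(0)|^2$. Hence
\[ p(N_1,N_2)=\begin{pmatrix}p(0)I&B(p'(0))\\0&p(0)I\end{pmatrix} \]
is a contraction. The linear polynomial $A$ is bounded by $1$ on $B_X$, and its value at $(N_1,N_2)$ has norm $\|\langle A,B\rangle\|$.
\end{proof}

We do not know whether the full analogue of Ando's theorem holds on the ball of $X_\theta$ for $\theta>0$.

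\subsection{Sketch of proof and organisation of the paper}

Theorem~\ref{thm:main} splits into two statements of a different nature.

\begin{theorem} \label{thm:necessary}
Every two-dimensional $2$-rigid space is an arc space.
\end{theorem}

\begin{theorem} \label{thm:sufficient}
For every $\theta\in[0,\pi]$, the space $X_\theta$ is rigid and its dual is isometric to $X_{\pi-\theta}$. The spaces $X_\theta$ are pairwise non-isometric.
\end{theorem}

Theorem~\ref{thm:sufficient} is a computation. A contraction on $X_\theta$ can be lifted to a pair of isometries obeying one linear matrix inequality. For the lifted maps, $I-\langle A,B\rangle^*\langle A,B\rangle$ turns out to be the tensor product of the two matrices that these inequalities declare to be positive.

For Theorem~\ref{thm:necessary}, we first show that any two extreme points of $B_X$ are incident with a common functional. It follows that a face of $B_X$ or of $B_{X^*}$ has at least four extreme points. The theorem of~\cite{ALPP21}, applied to this face, yields a $2\times2$ matrix which cannot define a contraction on $X$, and the obstruction is a disc containing the face and touching it in at least three points. If the face were larger than the convex hull of the contact points, we could fit in it a kite with three vertices on the circle, as in Figure~\ref{fig:kite}. From this kite-disc sandwiching we build a contraction which is not separable. The rest of the argument is elementary geometry.

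\begin{figure}[htbp] \begin{center}
\begin{tikzpicture}[scale=1.8]
 \draw[fill=gray!20] (0,0) circle (1);
 \draw[fill=gray!70] (20:1)--(0.1,0.72)--(160:1)--(265:1)--cycle;
 \draw[dashed] (20:1)--(160:1);
 \draw (20:1) node {$\bullet$} node[right] {$a$};
 \draw (160:1) node {$\bullet$} node[left] {$b$};
 \draw (265:1) node {$\bullet$} node[below] {$c$};
 \draw (0.1,0.72) node {$\bullet$} node[above] {$p$};
 \draw (33:1) node {$\circ$} node[above right] {$a'$};
\end{tikzpicture} \end{center}
\caption{A kite-disc sandwiching. The face contains the kite and lies in the disc. It has no point on the open upper arc from $a$ to $b$.}
\label{fig:kite}
\end{figure}

To deduce Theorem~\ref{thm:main} it remains to exclude higher dimensions. This part is known~\cite{Paulsen92,Pisier03}, and we recall the short argument.

\begin{proof}[Proof of Theorem~\ref{thm:main} in dimension $d\geq3$]
By John's theorem we may identify $X$ with $\C^d$ in such a way that $|x|\leq\|x\|\leq\sqrt d\,|x|$, where $|\cdot|$ is the Euclidean norm. Then $|\varphi|\leq\sqrt d\,\|\varphi\|$ on $X^*$. The operator $c(x):v\mapsto x\wedge v$ from $\C^d$ to $\Lambda^2\C^d$ has norm at most $|x|$. After padding with zeros, $A=c$ and $B=c/\sqrt d$ are thus contractions on $X$ and $X^*$. The operator $\sum_i c(e_i)\otimes c(e_i)$ maps $\sum_j e_j\otimes e_j$, of norm $\sqrt d$, to $2\sum_{i<j}(e_i\wedge e_j)^{\otimes2}$, of norm $\sqrt{2d(d-1)}$. Hence $\|\langle A,B\rangle\|\geq\sqrt{2(d-1)/d}>1$.
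\end{proof}

We prove Theorem~\ref{thm:sufficient} in Section~\ref{sec:arcs}. Section~\ref{sec:lemmata} contains the lemmata on $2$-rigid spaces, and Section~\ref{sec:necessary} assembles them into a proof of Theorem~\ref{thm:necessary}.

\section{Proof of Theorem~\ref{thm:sufficient}} \label{sec:arcs}

The rigidity of $X_\pi=\ell_1^2$, and hence of its dual $X_0$, is due to Paulsen. Indeed, a contraction on $\ell_1^2$ is a convex combination of maps $(\alpha,\beta)\mapsto\alpha U+\beta V$ with $U,V$ unitary, and diagonalising $U^*V$ shows that such a map is separable.

We now fix $\theta\in(0,\pi)$ and set $\zeta=e^{i\theta}$. Let $(e_0,e_1)$ be the canonical basis of $\C^2$, and let $\varphi_\lambda(\alpha,\beta)=\alpha+\beta\lambda$. The ball $B_{X_\theta^*}$ is the absolutely convex hull of $\{\varphi_\lambda \st \lambda\in S_\theta\}$.

We use the matrix Fej\'er--Riesz theorem~\cite[Chapter 6]{RR85}: if $P$ is a polynomial of degree at most $2k$ with coefficients in $M_n$, and $P(s)\geq0$ for all real $s$, then $P(s)=Q(s)^*Q(s)$ on $\R$ for a polynomial $Q$ of degree at most $k$ with coefficients in $M_n$. The next lemma derives from it a special case of the matrix Markov--Luk\'acs theorem (compare~\cite{DS02}).

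\begin{lemma} \label{lem:lift}
For $A_0,A_1\in M_n$, the following are equivalent.
\begin{enumerate}
\item The linear map $e_i\mapsto A_i$ is a contraction on $X_\theta$.
\item We have $\|\sigma A_0-\tau A_1\|\leq|\sigma-\tau\zeta|$ for all $\sigma,\tau\geq0$.
\item There are $C_0,C_1\in M_n$ such that the $2n\times n$ matrices $\hat A_i=\left(\begin{smallmatrix}A_i\\C_i\end{smallmatrix}\right)$ are isometries and $\re(\hat A_0^*\hat A_1)\geq(\cos\theta)I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma,\tau\geq0$, the norm of $(\sigma,-\tau)$ in $X_\theta$ is $|\sigma-\tau\zeta|$. Hence (1) implies (2).

Assume (2). The even polynomial
\[ P(s)=(s^4-2s^2\cos\theta+1)I-(s^2A_0-A_1)^*(s^2A_0-A_1) \]
is positive semi-definite on $\R$, so it equals $Q(s)^*Q(s)$ with $Q(s)=Q_0+sQ_1+s^2Q_2$. Comparing the coefficients of $s^4$, $s^0$ and $s^2$ gives
\begin{gather*}
I-A_0^*A_0=Q_2^*Q_2, \qquad I-A_1^*A_1=Q_0^*Q_0, \\
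2\re(A_0^*A_1)-2(\cos\theta)I=2\re(Q_2^*Q_0)+Q_1^*Q_1 .
\end{gather*}
Thus (3) holds with $C_0=Q_2$ and $C_1=-Q_0$.

Assume (3), and let $\xi$ be a unit vector. The number $z=\xi^*\hat A_0^*\hat A_1\xi$ satisfies $|z|\leq1$ and $\re z\geq\cos\theta$, so it belongs to $\conv S_\theta$. Therefore
\[ |(\alpha A_0+\beta A_1)\xi|^2\leq|\alpha|^2+|\beta|^2+2\re(\bar\alpha\beta z)\leq\max_{\lambda\in S_\theta}|\alpha+\beta\lambda|^2, \]
which is (1).
\end{proof}

For $n=1$, the equivalence of (1) and (2) says that
\begin{equation} \label{eq:hull}
B_{X_\theta} \textnormal{ is the absolutely convex hull of its unit vectors of the form } (\sigma,-\tau), \ \sigma,\tau\geq0 .
\end{equation}

We now introduce the tensor
\[ \omega=\sum_{i,j}\omega_{ij}\,e_i\otimes e_j \coloneqq \frac{-\zeta\,e_0\otimes e_0+e_1\otimes e_0-e_0\otimes e_1+\zeta\,e_1\otimes e_1}{2\sin\theta} \ \in X_\theta\otimes X_{\pi-\theta}, \]
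and write $\omega(\lambda,\mu)=\sum_{i,j}\omega_{ij}\lambda^i\mu^j$. It is a deformation of the tensor which appears in the CHSH inequality~\cite{CHSH69}, and everything rests on the following factorisation.

\begin{lemma} \label{lem:identity}
For all $\lambda,\mu\in\T$,
\begin{equation} \label{eq:identity}
1-|\omega(\lambda,\mu)|^2=\frac{(\re\lambda-\cos\theta)(\re\mu+\cos\theta)}{\sin^2\theta}.
\end{equation}
\end{lemma}

\begin{proof}
We have $2\sin\theta\cdot\omega(\lambda,\mu)=(\lambda-\zeta)+\mu(\zeta\lambda-1)$, together with
\[ |\lambda-\zeta|^2+|\zeta\lambda-1|^2=4-4\cos\theta\re\lambda, \qquad \overline{(\lambda-\zeta)}\,(\zeta\lambda-1)=2\cos\theta-2\re\lambda . \]
Hence $\sin^2\theta\cdot|\omega(\lambda,\mu)|^2=1-\cos\theta\re\lambda+(\cos\theta-\re\lambda)\re\mu$. Subtracting this from $\sin^2\theta$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sufficient}]
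We begin with duality. Define $J:X_\theta^*\to X_{\pi-\theta}$ by $J\varphi=(\varphi\otimes\mathrm{Id})(\omega)$. For $\lambda=e^{it}$ with $|t|\leq\theta$, we find
\[ J\varphi_\lambda=\frac{(\lambda-\zeta,\ \zeta\lambda-1)}{2\sin\theta}=-ie^{i(t+\theta)/2}\,(\sigma,-\tau), \qquad \sigma=\frac{\sin\frac{\theta-t}{2}}{\sin\theta}, \quad \tau=\frac{\sin\frac{\theta+t}{2}}{\sin\theta}. \]
Here $\sigma,\tau\geq0$, and every ratio $\sigma:\tau$ occurs as $t$ varies. The norm of such a vector in $X_{\pi-\theta}$ is attained at an endpoint $\mu$ of $S_{\pi-\theta}$. There $\re\mu=-\cos\theta$, so this norm is $|\omega(\lambda,\mu)|=1$ by~\eqref{eq:identity}. By~\eqref{eq:hull} applied to $\pi-\theta$, the map $J$ sends $B_{X_\theta^*}$ onto $B_{X_{\pi-\theta}}$. It is therefore an isometry.

We turn to rigidity. Let $A:X_\theta\to M_n$ and $B:X_\theta^*\to M_m$ be contractions. Then $BJ^{-1}$ is a contraction on $X_{\pi-\theta}$. Set $A_i=A(e_i)$ and $B_j=BJ^{-1}(e_j)$. Since $(\mathrm{Id}\otimes J)(\sum_i e_i\otimes e_i^*)=\omega$, we have
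\[ \langle A,B\rangle=\sum_{i,j}\omega_{ij}\,A_i\otimes B_j . \]
Lemma~\ref{lem:lift} provides isometries $\hat A_i$ and $\hat B_j$ such that the matrices $L=\hat A_0^*\hat A_1$ and $M=\hat B_0^*\hat B_1$ satisfy $\re L\geq(\cos\theta)I$ and $\re M\geq-(\cos\theta)I$. The matrix $\langle A,B\rangle$ consists of some of the rows of $\Omega=\sum_{i,j}\omega_{ij}\hat A_i\otimes\hat B_j$, and
\[ \Omega^*\Omega=\sum_{i,j,k,l}\overline{\omega_{ij}}\,\omega_{kl}\ \hat A_i^*\hat A_k\otimes\hat B_j^*\hat B_l . \]
The product $\hat A_i^*\hat A_k$ equals $L^*$, $I$ or $L$ according as $k-i$ is $-1$, $0$ or $1$, and similarly in the second factor. Thus $\Omega^*\Omega$ is obtained from the trigonometric polynomial $|\omega(\lambda,\mu)|^2$ by the linear substitution which sends $\bar\lambda,1,\lambda$ to $L^*,I,L$ and $\bar\mu,1,\mu$ to $M^*,I,M$. By~\eqref{eq:identity},
\[ I-\Omega^*\Omega=\frac{1}{\sin^2\theta}\,\big(\re L-(\cos\theta)I\big)\otimes\big(\re M+(\cos\theta)I\big)\geq0 . \]
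We conclude that $\|\langle A,B\rangle\|\leq\|\Omega\|\leq1$.

Finally we compare the spaces, now allowing $0<\theta\leq\pi$. For $\lambda\in S_\theta$ the functional $\varphi_\lambda$ is incident with $e_0$ and $e_1$. By~\eqref{eq:two}, the extreme lines of $B_{X_\theta^*}$ are exactly the lines $\C\varphi_\lambda$ with $\lambda\in S_\theta$. There are infinitely many of them, which distinguishes $X_\theta$ from $X_0$. The function $|\alpha+\beta\lambda|$ is constant on $S_\theta$ only if $\alpha\beta=0$, so the unimodular multiples of $e_0$ and $e_1$ are the only vectors incident with all the extreme functionals. An isometry from $X_\theta$ onto $X_{\theta'}$, with $\theta'>0$, is therefore a diagonal or antidiagonal unitary matrix. Its transpose induces a rotation or a reflection of $\T$ which maps $S_{\theta'}$ onto $S_\theta$. Hence $\theta=\theta'$. If $\theta<\pi$, we also see that $X_\theta$ has at most two isometries up to scalars.
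\end{proof}

\section{Preparatory lemmata} \label{sec:lemmata}

Throughout this section $X$ is a two-dimensional $2$-rigid space, so that every contraction $X\to M_2$ is separable. All the statements apply to $X^*$ as well.

\subsection{Points where the norm is attained}

\begin{lemma} \label{lem:contact}
Let $A$ be as in~\eqref{eq:separable}. Let $x\in B_X$, and let $\xi,\eta$ be unit vectors with $A(x)\xi=\eta$. Then the following hold.
\begin{enumerate}
\item For every $j$ we have $v_j^*\eta=\varphi_j(x)\,w_j^*\xi$. If $\varphi_j$ is not incident with $x$, then $v_j^*\eta=w_j^*\xi=0$.
\item We have $\sum_j w_jw_j^*\xi=\xi$ and $\sum_j v_jv_j^*\eta=\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a_j=w_j^*\xi$ and $b_j=v_j^*\eta$. Since $\sum_j\varphi_j(x)a_j\bar b_j=\eta^*A(x)\xi=1$,
\[ \sum_j|b_j-\varphi_j(x)a_j|^2+\sum_j\big(1-|\varphi_j(x)|^2\big)|a_j|^2=\sum_j|a_j|^2+\sum_j|b_j|^2-2\leq0 . \]
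All the terms on the left vanish, which is (1). Moreover $\sum|a_j|^2=\sum|b_j|^2=1$, so $\xi$ and $\eta$ lie in the kernels of the positive matrices $I-\sum w_jw_j^*$ and $I-\sum v_jv_j^*$ respectively.
\end{proof}

\subsection{Pairs of extreme points}

\begin{lemma} \label{lem:pairs}
Any two extreme points of $B_X$ are incident with a common functional.
\end{lemma}

By~\eqref{eq:two}, this functional is extreme whenever the two points are linearly independent.

\begin{proof}
Call $x\in B_X$ \emph{round} if there is a basis $(f,g)$ of $X^*$ such that $f(x)=1$ and $|f|^2+|g|^2\leq1$ on $B_X$. In that case $g$ vanishes exactly on $\C x$, and the only points of $B_X$ where $|f|=1$ are those of $\T x$.

We first check, by the usual Straszewicz argument, that every extreme point is a limit of round points. A maximiser on $B_X$ of a positive definite Hermitian form is round. Applying this to $|\varphi|^2+\e|\psi|^2$, for a basis $(\varphi,\psi)$ of $X^*$, and letting $\e\to0$, we see that the supremum of $|\varphi|$ over round points is $\|\varphi\|$. The set of round points is invariant under $\T$, so its closure is a compact set whose convex hull is $B_X$. This closure therefore contains the extreme points.

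By compactness of $B_{X^*}$, it now suffices to treat two linearly independent round points $x$ and $y$. Let $(f,g)$ and $(f',g')$ be the corresponding bases. Let $U$ be a compact neighbourhood of $\T y$ in $B_X$ which does not meet $\C x$. For $0<r<1$, define on $B_X\setminus\C x$ the function
\[ h_r=\frac{(1-|f|^2)(1-r^2|f'|^2)}{|g|^2}\ \geq\ 1-r^2|f'|^2\ >\ 0 . \]
Outside $U$ we have $h_r\geq1-|f'|^2$, which is bounded below by a positive constant independent of $r$. On the other hand $h_r(y)\to0$ as $r\to1$. So for $r$ close to $1$ the infimum of $h_r$ is attained at some $z\in U$. Let $t=h_r(z)^{1/2}>0$, and define
\[ A=\begin{pmatrix}f&tg\\0&rf'\end{pmatrix}:X\to M_2 . \]
A matrix $N=\left(\begin{smallmatrix}a&c\\0&d\end{smallmatrix}\right)$ with $|a|,|d|\leq1$ is a contraction if and only if the number
\[ \det(I-N^*N)=(1-|a|^2)(1-|d|^2)-|c|^2 \]
is non-negative. Hence $A$ is a contraction and $\|A(z)\|=1$. Write $A$ in the form~\eqref{eq:separable}.

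Let $\xi_0=(1,0)^{\mathrm t}$, so that $A(x)\xi_0=\xi_0$, and choose unit vectors with $A(z)\xi=\eta$. Since $tg(z)\neq0$, the vectors $\xi$ and $\eta$ cannot both be orthogonal to $\xi_0$. If $\xi^*\xi_0\neq0$, then Lemma~\ref{lem:contact}(2) gives $\sum_j(\xi^*w_j)(w_j^*\xi_0)\neq0$. For an index $j$ whose term is nonzero, Lemma~\ref{lem:contact}(1) shows that $\varphi_j$ is incident with both $x$ and $z$. If $\eta^*\xi_0\neq0$, we argue in the same way with the vectors $v_j$. Letting $U$ shrink to $\T y$ and passing to a limit, we obtain a functional incident with $x$ and $y$.
\end{proof}

\subsection{Matrices attached to a face}

Let $G\subset\C$ be a compact convex set. A matrix $T\in M_2$ is \emph{$G$-separable} if it is a finite sum
\begin{equation} \label{eq:G-separable}
T=\sum_j\lambda_j\,w_jw_j^*, \qquad \lambda_j\in G, \quad w_j\neq0, \quad \sum_j w_jw_j^*=I .
\end{equation}
In that case $\ell(T)=\sum_j\ell(\lambda_j)w_jw_j^*$ for every real affine function $\ell$.

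\begin{lemma} \label{lem:face}
Let $(x,y)$ be a basis of $X$ with $\|x\|=1$, let $G=G(x,y)$, and let $T\in M_2$. Assume that the map $A_T:\alpha x+\beta y\mapsto\alpha I+\beta T$ is a contraction.
\begin{enumerate}
\item The matrix $T$ is $G$-separable.
\item Assume moreover that $\|y\|=\|T\|=1$ and that $T$ has no eigenvalue in $\T$. Then the points $\lambda_j$ in~\eqref{eq:G-separable} all lie in $G\cap\T$, and they take at least three distinct values.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $A_T$ in the form~\eqref{eq:separable}, discarding zero terms. Since $A_T(x)=I$, Lemma~\ref{lem:contact} applies with any unit vector $\xi=\eta$. It shows that $|\varphi_j(x)|=1$, that $v_j=\overline{\varphi_j(x)}\,w_j$, and that $\sum w_jw_j^*=I$. This gives~\eqref{eq:G-separable} with $\lambda_j=\varphi_j(y)/\varphi_j(x)\in G$.

(2) Choose unit vectors with $T\xi=\eta$. They are linearly independent, since $T$ has no eigenvalue in $\T$. The decomposition~\eqref{eq:G-separable} is an instance of~\eqref{eq:separable} with $v_j=w_j$, so we may apply Lemma~\ref{lem:contact} at the point $y$. If $|\lambda_j|<1$, then $w_j$ is orthogonal to both $\xi$ and $\eta$, which is impossible. If the $\lambda_j$ took at most two values, then $T$ would be an affine function of a Hermitian matrix. It would be normal, and would have an eigenvalue of modulus $\|T\|=1$.
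\end{proof}

\subsection{A non-separable matrix}

Recall that the minimal tensor product of two proper cones is the cone generated by the products of their elements. The maximal tensor product consists of the tensors on which all products of positive functionals are non-negative. It is proved in~\cite[Theorems 1--3]{ALPP21} that a finite-dimensional proper cone which is not simplicial admits a kite-square sandwiching, and that for any two such cones the minimal tensor product, which is closed, is strictly smaller than the maximal one. We need the following instance.

\begin{lemma} \label{lem:ALPP}
Let $G\subset\C$ be a compact convex set with at least four extreme points. There is $T\in M_2$ with $W(T)\subset\inter G$ which is not $G$-separable.
\end{lemma}

\begin{proof}
The cone $\mathcal C=\{(t\lambda\,;t) \st \lambda\in G,\ t\geq0\}\subset\C\times\R$ and the cone $\PSD_2$ of positive semi-definite $2\times2$ matrices are proper and not simplicial. Through $(\lambda\,;t)\otimes P\mapsto(\lambda P\,;tP)$, we view tensors as pairs $(T\,;H)$ with $T,H\in M_2$ and $H$ Hermitian. Such a pair is in the maximal tensor product when $(\xi^*T\xi\,;\xi^*H\xi)\in\mathcal C$ for all $\xi$. It is in the minimal one when $T=\sum\lambda_jw_jw_j^*$ and $H=\sum w_jw_j^*$ with $\lambda_j\in G$.

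Take a pair in the former but not in the latter, and add to it a small positive multiple of $(\gamma I\,;I)$, with $\gamma\in\inter G$. The new pair is still outside the minimal tensor product, and $(\xi^*T\xi\,;\xi^*H\xi)\in\inter\mathcal C$ for all $\xi\neq0$. In particular $H$ is positive definite, and $H^{-1/2}TH^{-1/2}$ has the required properties.
\end{proof}

The numerical range of this matrix respects every half-plane containing the face. Since it does not define a contraction, it has to violate a constraint coming from a disc.

\begin{proposition} \label{prop:disc}
Let $x\in X$ be a unit vector such that $F(x)$ has at least four extreme points. There is a unit vector $y$, linearly independent of $x$, such that $G(x,y)\cap\T$ has at least three points.
\end{proposition}

\begin{proof}
Complete $x$ to a basis $(x,y_0)$ and set $G=G(x,y_0)$. Let $T$ be given by Lemma~\ref{lem:ALPP}, and pick $\gamma\in\inter G$. For $s\in[0,1]$, let $T_s=(1-s)\gamma I+sT$, and let $A_s$ be the map $\alpha x+\beta y_0\mapsto\alpha I+\beta T_s$. Then $A_0$ is a contraction by~\eqref{eq:lower}, while $A_1$ is not, by Lemma~\ref{lem:face}(1). Let $s_0<1$ be the largest $s$ for which $A_s$ is a contraction.

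Put $h(z)=\max_{\lambda\in G}\re(z\lambda)$ for $z\in\C$. By~\eqref{eq:lower} we have $\|x+zy_0\|^2\geq1+2h(z)$. The sets $W(T_s)$ all lie in one compact subset of $\inter G$, so there are $\e,K>0$ such that
\[ \|I+zT_s\|^2\leq1+2h(z)-\e|z|+K|z|^2 \qquad \textnormal{for all } z\in\C \textnormal{ and } s\in[0,1]. \]
Consequently $\|A_s(u)\|\leq\|u\|$ for all $s$ and all $u$ in the set
\[ \{\alpha x+\beta y_0 \st K|\beta|<\e|\alpha|\}, \]
which is open and contains $\T x$. For each $s>s_0$ there is a unit vector $u_s$ with $\|A_s(u_s)\|>1$, and it lies outside this set. Let $y$ be a limit point of $u_s$ as $s$ decreases to $s_0$. Then $y=\alpha x+\beta y_0$ is a unit vector with $\beta\neq0$, and the matrix $T'=A_{s_0}(y)=\alpha I+\beta T_{s_0}$ has norm $1$.

We have $G(x,y)=\alpha+\beta G\subset\D$ and $W(T')\subset\inter G(x,y)$. In particular $T'$ has no eigenvalue in $\T$. We conclude by Lemma~\ref{lem:face}(2), applied to the basis $(x,y)$ and the matrix $T'$.
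\end{proof}

\subsection{The kite-disc sandwiching}

The matrices in the next proof are compressions of $3\times3$ unitary matrices. They are familiar from the connection between numerical ranges and Poncelet's theorem~\cite{GauWu98}, which however is not needed here.

\begin{proposition} \label{prop:kite}
Let $(x,y)$ be a basis of $X$ made of unit vectors. Let $G=G(x,y)$, and assume that $S=G\cap\T$ has at least three points. Then $G=\conv S$.
\end{proposition}

\begin{proof}
We have $\conv S\subset G\subset\D$. Suppose that there is $p\in G\setminus\conv S$. Then $p$ lies beyond a gap of $S$, with endpoints $a$ and $b$. Choose $c\in S\setminus\{a,b\}$, so that $G$ contains the kite with vertices $a,p,b,c$ (Figure~\ref{fig:kite}). Let $\ell_a,\ell_b,\ell_c$ be the barycentric coordinates with respect to the triangle $abc$. The function $\ell_c$ is non-negative on $S$, and it is negative at $p$ and on the gap. The functions $\ell_a$ and $\ell_b$ are positive on the gap.

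We first define the matrix. Let $\nu=(1,1,1)^{\mathrm t}/\sqrt3$, and let $V:\C^2\to\C^3$ be an isometry onto $\nu^\perp$. Let $w_1,w_2,w_3$ be the columns of $V^*$. They satisfy $\sum w_j=0$ and $\sum w_jw_j^*=I$, and any two of them are linearly independent. For $a'$ equal to $a$ or in the gap, we set
\[ D=\diag(a',b,c), \qquad T=V^*DV=a'w_1w_1^*+bw_2w_2^*+cw_3w_3^* . \]
Since $I-VV^*=\nu\nu^*$, we have
\[ I-T^*T=ff^*, \qquad \textnormal{where } f=V^*D^*\nu=\frac{\overline{(a'-b)}\,w_1+\overline{(c-b)}\,w_3}{\sqrt3} . \]
In particular $\|T\|=1$. If $T\xi=\mu\xi$ with $\xi\neq0$ and $|\mu|=1$, then $DV\xi=\mu V\xi$. This is impossible, because the eigenvectors of $D$ are coordinate vectors and do not belong to $\nu^\perp$. So $T$ has no eigenvalue in $\T$. Finally,
\begin{equation} \label{eq:barycentric}
\ell_a(T)=\ell_a(a')w_1w_1^*, \qquad \ell_b(T)=\ell_b(a')w_1w_1^*+w_2w_2^*, \qquad \ell_c(T)=\ell_c(a')w_1w_1^*+w_3w_3^* .
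\end{equation}

Set $K=\max\{1,|\ell_a(p)|,|\ell_b(p)|\}/|\ell_c(p)|$. For $a'=a$, each of the three matrices
\begin{equation} \label{eq:three}
\ell_a(T)+\tau K\ell_c(T), \qquad \ell_b(T)+\tau K\ell_c(T), \qquad ff^*+\tau K\ell_c(T)
\end{equation}
is positive definite at $\tau=1$, being the sum of two positive matrices of rank one with distinct ranges. We fix $a'$ in the gap, so close to $a$ that this remains true. By~\eqref{eq:barycentric} the three matrices are positive semi-definite at $\tau=0$. They are therefore positive semi-definite for all $\tau\in[0,1]$.

We claim that $A_T$ is a contraction. Let $\alpha x+\beta y\in B_X$. Put $\kappa=|\beta|^2$, and consider the real affine function $m(\lambda)=1-|\alpha|^2-|\beta|^2-2\re(\bar\alpha\beta\lambda)$. Then
\begin{align}
1-|\alpha+\beta\lambda|^2&=m(\lambda)+\kappa(1-|\lambda|^2), \label{eq:scalar}\\
I-(\alpha I+\beta T)^*(\alpha I+\beta T)&=m(T)+\kappa ff^* . \label{eq:matrix}
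\end{align}
By~\eqref{eq:lower}, the quantity~\eqref{eq:scalar} is non-negative at the four vertices of the kite. Hence $m(a),m(b),m(c)\geq0$ and $m(p)+\kappa\geq0$. Since $m=m(a)\ell_a+m(b)\ell_b+m(c)\ell_c$ and $\ell_c(p)<0$, the last inequality implies
\[ m(c)=\tau K\big(m(a)+m(b)+\kappa\big) \qquad \textnormal{for some } \tau\in[0,1]. \]
The matrix~\eqref{eq:matrix} is then the linear combination of the three matrices~\eqref{eq:three} with the non-negative coefficients $m(a)$, $m(b)$ and $\kappa$. It is positive semi-definite, and the claim follows.

By Lemma~\ref{lem:face}, the matrix $T$ has a decomposition~\eqref{eq:G-separable} in which all the $\lambda_j$ belong to $S$. Since $\ell_c\geq0$ on $S$, we get $\ell_c(T)\geq0$. But $\ell_c(a')<0$, so by~\eqref{eq:barycentric} the quadratic form of $\ell_c(T)$ is negative on nonzero vectors orthogonal to $w_3$. This is a contradiction.
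\end{proof}

\section{Proof of Theorem~\ref{thm:necessary}} \label{sec:necessary}

Let $X$ be a two-dimensional $2$-rigid space. We first show that a single face with four extreme points determines the whole dual ball.

\begin{proposition} \label{prop:circle}
Let $x\in X$ be a unit vector such that $F(x)$ has at least four extreme points. There is a unit vector $y$, linearly independent of $x$, such that every extreme point of $B_{X^*}$ is incident with both $x$ and $y$.
\end{proposition}

\begin{proof}
Let $y$ be given by Proposition~\ref{prop:disc}, and let $S=G(x,y)\cap\T$. The set $G(y,x)\cap\T$ is the complex conjugate of $S$. By Proposition~\ref{prop:kite}, applied to the bases $(x,y)$ and $(y,x)$, we have $G(x,y)=\conv S$, and $G(y,x)$ is the complex conjugate of $\conv S$. In particular, an extreme point of $B_{X^*}$ which is incident with one of $x$ and $y$ is incident with the other.

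Define a continuous map $\rho:X^*\setminus\{0\}\to\D$ by
\[ \rho(\varphi)=\begin{cases}\varphi(y)/\varphi(x)&\textnormal{if }|\varphi(y)|\leq|\varphi(x)|,\\[2pt] \overline{\varphi(x)/\varphi(y)}&\textnormal{if }|\varphi(x)|\leq|\varphi(y)|.\end{cases} \]
If $\rho(\varphi)\in\conv S$, then $\varphi$ is a multiple of an element of $F(x)$ or of $F(y)$. If in addition $\|\varphi\|=1$, then $\varphi$ is incident with $x$ or with $y$.

Suppose that some extreme point $\varphi_0$ of $B_{X^*}$ is incident with neither $x$ nor $y$. Then $\rho(\varphi_0)$ lies beyond a gap of $S$, with endpoints $a$ and $b$. Choose $c\in S\setminus\{a,b\}$, and let $\varphi_1\in F(x)$ satisfy $\varphi_1(y)=c$. It is extreme by~\eqref{eq:two}. By Lemma~\ref{lem:pairs} applied to $X^*$, some $z\in B_X$ is incident with both $\varphi_0$ and $\varphi_1$. After multiplying them by phases, which does not change $\rho$, we may assume that $\varphi_0(z)=\varphi_1(z)=1$.

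The functionals $\varphi_t=(1-t)\varphi_0+t\varphi_1$, for $t\in[0,1]$, then have norm $1$. For $t<1$ they satisfy $|\varphi_t(x)|<1$ and $|\varphi_t(y)|<1$, so that $\rho(\varphi_t)\notin\conv S$. However, the path $t\mapsto\rho(\varphi_t)$ stays in $\D$ and joins two points strictly separated by the line $(ab)$. It must meet the chord $[a,b]\subset\conv S$ at some $t<1$, a contradiction.
\end{proof}

\begin{lemma} \label{lem:rich}
One of the balls $B_X$ and $B_{X^*}$ has a face with at least four extreme points.
\end{lemma}

\begin{proof}
We first note that one of the two balls has infinitely many extreme lines. Suppose not, and let $\C\varphi_1,\dots,\C\varphi_k$ be the extreme lines of $B_{X^*}$, with $\|\varphi_j\|=1$. The closed sets $\Gamma_j=\{\C x \st x\neq0,\ |\varphi_j(x)|=\|x\|\}$ cover the projective line of $X$, which is a $2$-sphere. A point common to two of them is an extreme line of $B_X$, by~\eqref{eq:two}, so there are only finitely many such points. Since a sphere minus a finite set is connected and dense, one of the $\Gamma_j$ is the whole sphere. This is absurd, as $\varphi_j$ has a nonzero kernel.

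By symmetry, assume that $B_X$ has infinitely many extreme lines, and fix an extreme point $x_0$. If $F(x_0)$ has at least four extreme points, we are done. Otherwise, Lemma~\ref{lem:pairs} shows that each extreme point of $B_X$ outside $\C x_0$ is incident with one of the at most three extreme points of $F(x_0)$. One of these functionals is then incident with infinitely many pairwise independent extreme points, and the face of $B_X$ which it defines has infinitely many extreme points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
By Theorem~\ref{thm:sufficient}, the dual of an arc space is an arc space. In view of Lemma~\ref{lem:rich}, we may therefore assume that some face $F(x)$ of $B_{X^*}$ has at least four extreme points. Let $y$ be given by Proposition~\ref{prop:circle}, and identify $X$ with $\C^2$ using the basis $(x,y)$. Write again $\varphi_\lambda(\alpha,\beta)=\alpha+\beta\lambda$. The extreme points of $B_{X^*}$ are the unimodular multiples of the functionals $\varphi_\lambda$, for $\lambda$ in the closed set $S=G(x,y)\cap\T$, which has at least four points. Hence
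\[ \|(\alpha,\beta)\|=\max_{\lambda\in S}|\alpha+\beta\lambda| . \]
If $S$ has at most one gap, then it is a rotation of some $S_\theta$ and the proof is complete.

Consider a gap with endpoints $a,b$, and let $\mu\in\T$ be its midpoint. For $t>0$, let $u_t$ be the unit vector positively proportional to $(1,t\bar\mu)$. Since
\[ |1+t\bar\mu\lambda|^2=1+t^2+2t\re(\bar\mu\lambda) \qquad \textnormal{for } \lambda\in\T, \]
the extreme functionals incident with $u_t$ are exactly the unimodular multiples of $\varphi_a$ and $\varphi_b$. By~\eqref{eq:two}, the vectors $u_t$ are extreme points of $B_X$. They are pairwise linearly independent.

Suppose that there is a second gap, and let $(u_t')_{t>0}$ be the corresponding vectors. The vectors $u_1$ and $u_1'$ are linearly independent, so by Lemma~\ref{lem:pairs} they are incident with a common extreme functional. The two gaps thus share an endpoint, say $b$. Let $d$ be the other endpoint of the second gap. We have $d\neq a$, since $S$ has more than two points.

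The face of $B_X$ defined by $\varphi_b$ contains a multiple of each $u_t$, so it has infinitely many extreme points. We apply Proposition~\ref{prop:circle} to $X^*$. It gives a unit functional $\psi$, linearly independent of $\varphi_b$, which is incident with every extreme point of $B_X$. By~\eqref{eq:two}, $\psi$ is extreme. Being incident with $u_1$, it is a multiple of $\varphi_a$, and being incident with $u_1'$, it is a multiple of $\varphi_d$. This contradicts $a\neq d$. So $S$ has at most one gap, and $X$ is an arc space.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFJS95}
A.~Arias, T.~Figiel, W.~B. Johnson and G.~Schechtman.
\newblock Banach spaces with the $2$-summing property.
\newblock {\em Trans. Amer. Math. Soc.}, 347:3835--3857, 1995.

\bibitem{ALPP21}
G.~Aubrun, L.~Lami, C.~Palazuelos and M.~Pl\'avala.
\newblock Entangleability of cones.
\newblock {\em Geom. Funct. Anal.}, 31:181--205, 2021.

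\bibitem{BM95}
B.~Bagchi and G.~Misra.
\newblock Contractive homomorphisms and tensor product norms.
\newblock {\em Integral Equations Operator Theory}, 21:255--269, 1995.

\bibitem{BP91}
D.~P. Blecher and V.~I. Paulsen.
\newblock Tensor products of operator spaces.
\newblock {\em J. Funct. Anal.}, 99:262--292, 1991.

\bibitem{ChoiLi01}
M.-D. Choi and C.-K. Li.
\newblock Constrained unitary dilations and numerical ranges.
\newblock {\em J. Operator Theory}, 46:435--447, 2001.

\bibitem{CHSH69}
J.~F. Clauser, M.~A. Horne, A.~Shimony and R.~A. Holt.
\newblock Proposed experiment to test local hidden-variable theories.
\newblock {\em Phys. Rev. Lett.}, 23:880--884, 1969.

\bibitem{DS02}
H.~Dette and W.~J. Studden.
\newblock Matrix measures, moment spaces and Favard's theorem for the interval $[0,1]$ and $[0,\infty)$.
\newblock {\em Linear Algebra Appl.}, 345:169--193, 2002.

\bibitem{GauWu98}
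H.-L. Gau and P.~Y. Wu.
\newblock Numerical range of $S(\phi)$.
\newblock {\em Linear Multilinear Algebra}, 45:49--73, 1998.

\bibitem{GMMR26}
R.~Gupta, A.~Mal, G.~Misra and S.~K. Ray.
\newblock Extreme points, positive Grothendieck constants and tensor norms.
\newblock arXiv:2607.08441, 2026.

\bibitem{MPV19}
G.~Misra, A.~Pal and C.~Varughese.
\newblock Contractivity and complete contractivity for finite dimensional Banach spaces.
\newblock {\em J. Operator Theory}, 82:23--47, 2019.

\bibitem{Parrott70}
S.~Parrott.
\newblock Unitary dilations for commuting contractions.
\newblock {\em Pacific J. Math.}, 34:481--490, 1970.

\bibitem{Paulsen92}
V.~I. Paulsen.
\newblock Representations of function algebras, abstract operator spaces, and Banach space geometry.
\newblock {\em J. Funct. Anal.}, 109:113--129, 1992.

\bibitem{Paulsen02}
V.~I. Paulsen.
\newblock {\em Completely Bounded Maps and Operator Algebras}.
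\newblock Cambridge University Press, 2002.

\bibitem{Pisier03}
G.~Pisier.
\newblock {\em Introduction to Operator Space Theory}.
\newblock Cambridge University Press, 2003.

\bibitem{Ray20}
S.~K. Ray.
\newblock On isometric embedding $\ell_p^m\to S_\infty$ and unique operator space structure.
\newblock {\em Bull. Lond. Math. Soc.}, 52:437--447, 2020.

\bibitem{RR85}
M.~Rosenblum and J.~Rovnyak.
\newblock {\em Hardy Classes and Operator Theory}.
\newblock Oxford University Press, 1985.

\end{thebibliography}

\end{document}
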